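\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true, urlcolor=black, citecolor=black, linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
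\DeclareMathOperator{\Emb}{Emb}

\begin{document}

\title{The smoothness threshold for oscillation stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert sphere is oscillation stable for smooth colourings: a real function on the unit sphere of $\ell_2$ with a uniformly continuous second derivative is almost constant on the unit sphere of some infinite-dimensional subspace. For such colourings of orthonormal $d$-tuples we compute the exact compact big Ramsey degree, which is the space of maximal chains of positive semidefinite matrices between $0$ and the identity. Both results extend to $\ell_p$ for even $p$, with $p$ derivatives in place of two. This order of smoothness is optimal: we construct a distorting norm on $\ell_p$ whose derivative of order $p-1$ is Lipschitz on the sphere. The construction is an explicit relabelling process on finitely supported measures. It also gives a solution to the distortion problem that involves no Tsirelson-type space.
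\end{abstract}

\maketitle

\section{Introduction}

Throughout, Banach spaces are real, and \textit{subspace} means closed infinite-dimensional vector subspace. We write $S_X$ for the unit sphere of $X$, and $\osc(f) = \sup f - \inf f$ for the oscillation of a real function $f$. Following Bice--de Rancourt--Hubi\v{c}ka--Kone\v{c}n\'y \cite{BRHK}, a function $f \colon S_X \to \R$ \textit{stabilizes} if $\osc(f\restriction_{S_Y})$ can be made arbitrarily small by choosing a subspace $Y$ linearly isometric to $X$. Gowers \cite{Gowers} proved that all uniformly continuous functions on the sphere of $c_0$ stabilize. The same is shown in \cite{BRHK} for weak-* Borel, uniformly continuous functions on the sphere of $\ell_\infty$, and Nguyen Van Th\'e--Sauer \cite{NVTS} proved a metric counterpart for the Urysohn sphere. The Hilbert space behaves differently. Call an equivalent norm on $X$ \textit{distorting} if its oscillation on $S_Y$ is bounded away from $0$ as $Y$ ranges over all subspaces. Odell--Schlumprecht \cite{OS} solved the distortion problem by finding a distorting norm on each $\ell_p$, $1<p<\infty$.

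\smallskip

This theorem leaves two natural problems. The first is to delimit the phenomenon, and to find out how much infinite Ramsey theory the Hilbert space does support. The \textit{compact big Ramsey degrees} of \cite{BRD} were introduced partly with the theorem of Odell--Schlumprecht in mind. The second is to distort the Hilbert space directly, since the proof in \cite{OS} transfers the distortion from a space of Tsirelson type. The wish for a direct or combinatorial argument is expressed in \cite{Pestov} and in \cite{BRHK}. We address both problems by locating the exact order of smoothness at which distortion disappears.

\smallskip

Let $m \geq 1$ be an integer and $0<\alpha \leq 1$. An $m$ times Fr\'echet differentiable function $f \colon X \to \R$ is of \textit{class $C^{m,+}$} if $D^m f$ is uniformly continuous on bounded sets, and of \textit{class $C^{m,\alpha}$} if $D^m f$ is $\alpha$-H\"older on bounded sets. A function on a subset of $X$ belongs to one of these classes if it extends to a function of that class on $X$. A norm does if its restriction to $\{1/2 \leq \|x\| \leq 2\}$ does. Uniformly continuous functions on $S_{\ell_2}$ are uniform limits of real analytic functions \cite{Kurzweil}, and also of functions of class $C^{1,1}$ \cite{NS, LL}, so neither property implies stabilization. Our first result says that slightly more than $C^{1,1}$ is enough.

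\begin{thm}\label{thm:Stab}
Every function $f \colon S_{\ell_2} \to \R$ of class $C^{2,+}$ stabilizes. More generally, if $p$ is an even integer, every function $f \colon S_{\ell_p} \to \R$ of class $C^{p,+}$ stabilizes.
\end{thm}

\noindent The closest earlier positive results that we know are those of Habala--H\'ajek \cite{HH} on the stabilization of polynomials (see also \cite[Chapter 2]{HJ}). Theorem \ref{thm:Stab} does not reduce to that case by approximation: by Nemirovskii--Semenov \cite{NS}, a function on the Hilbert ball may have bounded derivatives of all orders without being a uniform limit of polynomials.

\smallskip

The same method handles colourings of tuples. For a subspace $Y \subseteq \ell_2$, let $\cO_d(Y)$ be the set of orthonormal $d$-tuples in $Y$. Let $\cK_d$ be the set of paths $\gamma$ from $[0,d]$ to the symmetric $d \times d$ matrices that are nondecreasing for the positive semidefinite order and satisfy $\gamma(0)=0$, $\gamma(d)=I$ and $\tr \gamma(t)=t$. These are the maximal chains between $0$ and $I$, parametrized by the trace, and they form a compact space for the uniform distance. Given $x \in \cO_d(\ell_2)$, let $G_n$ be the Gram matrix of the tuple obtained by keeping only the first $n$ coordinates of its vectors. The polygonal line through $G_0, G_1, G_2, \ldots$ defines an element $\tp(x)$ of $\cK_d$, the \textit{type} of $x$.

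\begin{thm}\label{thm:Degrees}
Let $d \geq 1$.
\begin{enumerate}[(1)]
\item For every $f \colon \cO_d(\ell_2) \to \R$ of class $C^{2,+}$, there is a continuous $\varphi \colon \cK_d \to \R$ such that, for every $\eps>0$, we have $|f - \varphi \circ \tp| \leq \eps$ on $\cO_d(Y)$ for some subspace $Y$.
\item For every subspace $Y$, the set $\tp(\cO_d(Y))$ is dense in $\cK_d$.
\item For every continuous $\varphi \colon \cK_d \to \R$, the function $\varphi \circ \tp$ is a uniform limit on $\cO_d(\ell_2)$ of continuous polynomials.
\end{enumerate}
\end{thm}

\noindent Items (1) and (2) are the analogues of the universality and persistence conditions that define a big Ramsey degree, and item (3) shows that smooth colourings see all of the type. In this sense $\cK_d$ is the exact compact big Ramsey degree of $\ell_2^d$ in $\ell_2$ for colourings of class $C^{2,+}$. It is a Hilbertian counterpart of the explicit description announced for $\ell_\infty$ in \cite{BRD}. For Lipschitz colourings there is no such degree even when $d=1$, because \cite{OS} provides infinitely many uniformly separated subsets of $S_{\ell_2}$ that each meet every subspace. A version of Theorem \ref{thm:Degrees} for all even $p$ is given in Theorem \ref{thm:DegreesP}.

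\smallskip

Together with a theorem of Deville \cite{Deville}, Theorem \ref{thm:Stab} gives a result valid in every Banach space.

\begin{thm}\label{thm:General}
Every infinite-dimensional Banach space $X$ has an equivalent norm with the following property: if $f \colon X \to \R$ is of class $C^{m,+}$ for all $m$, and $\eps>0$, then $\osc(f\restriction_{S_Y}) \leq \eps$ for some subspace $Y$. If $X$ contains no isomorphic copy of any $\ell_p$ with $p$ even, then the original norm has this property.
\end{thm}

Our last result shows that the smoothness assumption of Theorem \ref{thm:Stab} is optimal for every even $p$, already for norms.

\begin{thm}\label{thm:Sharp}
Let $1<p<\infty$, and write $p=m+\alpha$ with $m$ an integer and $0<\alpha \leq 1$. Then $\ell_p$ has a distorting norm of class $C^{m,\alpha}$.
\end{thm}

\noindent For even $p$, the threshold thus lies between $C^{p-1,1}$ and $C^{p,+}$. For the other values of $p$, the distorting norm is as smooth on the H\"older scale as any equivalent norm on $\ell_p$ can be (see \cite[Chapter V]{DGZ}). When $p \leq 2$, Theorem \ref{thm:Sharp} can be obtained by regularizing the norms of \cite{OS} by infimal convolution. That method stops at $C^{1,1}$, so for $p>2$ a new construction is needed. Ours is a finite process that changes labels attached to the mass of a vector, according to the single formula \eqref{eq:Odds}. It uses no auxiliary Banach space, and as a by-product we get a short, direct proof of the Odell--Schlumprecht theorem that $\ell_2$ is arbitrarily distortable.

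\smallskip

Several ideas in the proofs have classical sources. The positive results adapt Lindeberg's proof of the central limit theorem, in the operator form due to Trotter \cite{Trotter}. Expectations are replaced with iterated ultrafilter limits, as used by Krivine--Maurey \cite{KM}, and the Laplacian with a variant of L\'evy's Laplacian. Summing Taylor expansions along the basis of $\ell_p$ goes back to Kurzweil \cite{Kurzweil}, and the gap between $C^{1,1}$ and $C^{2,+}$ on the Hilbert space was first observed, for uniform approximation, in \cite{NS}. On the negative side, the passage from $\ell_1$ to $\ell_p$ through the Mazur map comes from \cite{OS}. The two rounds of averaging on which we test our process are modelled on the $\ell_1$-averages and rapidly increasing sequences of Schlumprecht \cite{Schlumprecht} and Gowers--Maurey \cite{GM}.

\smallskip

Section \ref{sec:Smooth} contains two preliminary lemmas. Theorems \ref{thm:Stab} and \ref{thm:Degrees} are proved in Section \ref{sec:Even}, and Theorem \ref{thm:General} in Section \ref{sec:General}. Section \ref{sec:Process} describes the relabelling process, from which Theorem \ref{thm:Sharp} is deduced in Section \ref{sec:Norms}. The last two sections do not depend on Sections \ref{sec:Even} and \ref{sec:General}.

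\bigskip

\section{Smooth functions}\label{sec:Smooth}

We let $\N=\{0,1,2,\ldots\}$, write $x(n)$ for the entries of a sequence $x$, and denote the unit vectors by $e_n$. Products, powers and absolute values of real sequences are taken coordinatewise. For finitely supported $u$ and $v$, the notation $u<v$ means that $\max \supp u < \min \supp v$. A \textit{block sequence} is a sequence $u_0<u_1<\cdots$ of nonzero vectors, and its closed span is a \textit{block subspace}. Block subspaces of $\ell_p$ are linearly isometric to $\ell_p$. By the usual gliding hump argument, for every subspace $Y \subseteq \ell_p$ and every $\eta>0$, there is a block subspace whose unit vectors all lie within $\eta$ of $S_Y$.

\smallskip

The derivative $D^jf(x)$ is a symmetric $j$-linear form, and we abbreviate $D^jf(x)(h,\ldots,h)$ to $D^jf(x)h^j$. If $f$ is of class $C^{m,+}$, then $f, Df, \ldots, D^mf$ are bounded on bounded sets.

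\begin{defin}
Let $B$ be a Banach space or an open ball in one, let $m \geq 1$ and $M>0$, and let $\omega \colon [0,\infty) \to [0,\infty)$ be nondecreasing, with limit $0$ at $0$. We denote by $\cF(B,m,M,\omega)$ the set of $m$ times differentiable functions $g \colon B \to \R$ such that, for all $x,y \in B$,
$$\|D^jg(x)\| \leq M \quad (0 \leq j \leq m), \qquad \|D^mg(x)-D^mg(y)\| \leq \omega(\|x-y\|).$$
\end{defin}

\begin{lem}\label{lem:Closed}
The pointwise limit, along an ultrafilter, of a sequence $(g_n)$ in $\cF(B,m,M,\omega)$ belongs to $\cF(B,m,M,\omega)$.
\end{lem}

\begin{proof}
For $j \leq m$, let $G_j(x)$ be the pointwise limit of the forms $D^jg_n(x)$. For $j<m$ we have
$$\|D^jg_n(x+h)-D^jg_n(x)-D^{j+1}g_n(x)(h,\cdot,\ldots,\cdot)\| \leq \|h\| \max\big(M\|h\|,\omega(\|h\|)\big).$$
This inequality passes to the limit, so $G_j=D^jG_0$ for all $j \leq m$. The inequalities defining $\cF(B,m,M,\omega)$ pass to the limit as well.
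\end{proof}

The second lemma is classical (see Pe{\l}czy\'nski \cite{Pelczynski}); we include its proof.

\begin{lem}\label{lem:LowOrder}
If $1 \leq j<p$ and $A$ is a bounded $j$-linear form on $\ell_p$, then $A(e_n,\ldots,e_n) \to 0$.
\end{lem}

\begin{proof}
Let $I \subseteq \N$ be finite. Take independent random signs $\sigma_{s,n}$ for $1 \leq s<j$ and $n \in I$, and let $\sigma_{j,n}$ be the product of $\sigma_{1,n}, \ldots, \sigma_{j-1,n}$ and of the sign of $A(e_n,\ldots,e_n)$. Then
$$\sum_{n \in I}|A(e_n,\ldots,e_n)| = \mathbb{E}\, A\Big(\sum_{n \in I}\sigma_{1,n}e_n,\ldots,\sum_{n \in I}\sigma_{j,n}e_n\Big) \leq \|A\|\,|I|^{j/p}.$$
Since $j/p<1$, the conclusion follows.
\end{proof}

\bigskip

\section{The spaces \texorpdfstring{$\ell_p$ for even $p$}{lp for even p}}\label{sec:Even}

In this section we prove Theorems \ref{thm:Stab} and \ref{thm:Degrees}. Fix an even integer $p \geq 2$ and an integer $d \geq 1$, and let $|\cdot|$ be the $\ell_p$-norm on $\R^d$. We view a tuple $x=(x_1,\ldots,x_d)$ in $X := (\ell_p)^d$ as a sequence of vectors $x(n) \in \R^d$, and we put $\|x\|^p := \sum_n |x(n)|^p$. For $a \in \R^d$ and $u \in \ell_p$, let $a \otimes u := (a_1u,\ldots,a_du) \in X$.

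\smallskip

Let $V$ be the space of homogeneous polynomials of degree $p$ on $\R^d$, and for $a \in \R^d$ let $\widehat{a} := \langle a,\cdot \rangle^p \in V$. The coefficients of $\widehat a$ are nonzero multiples of the monomials of degree $p$ in $a$. Hence every element of $V$ can be written as $a \mapsto L(\widehat a)$ for a unique $L \in V^*$, and the vectors $\widehat a$ span $V$. Let $\tau \in V^*$ be given by $\tau(\widehat a)=|a|^p$, and consider the compact convex set
$$\Delta := \conv\{\widehat a \mid |a|=1\}.$$
We give $V$ the norm whose unit ball is $\conv(\Delta \cup -\Delta)$. Thus $\|L\|=\sup_{|a|=1}|L(\widehat a)|$ for $L \in V^*$, and $\|\tau\|=1$. For $x \in X$, let $P(x) := \sum_n \widehat{x(n)}$. This is the polynomial $\xi \mapsto \|\xi_1x_1+\cdots+\xi_dx_d\|_p^p$.

\begin{defin}
Let $x \in X$, and put $s_n := \sum_{i<n}|x(i)|^p$. The \textit{type} of $x$ is the path $\tp(x) \colon [0,\infty) \to V$ that takes the value $\sum_{i<n}\widehat{x(i)}$ at $s_n$, is affine on each $[s_n,s_{n+1}]$, and is equal to $P(x)$ on $[\|x\|^p,\infty)$.
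\end{defin}

\noindent The slopes of $\tp(x)$ before time $\|x\|^p$ belong to $\Delta$, so this path is $1$-Lipschitz. We compare paths in the uniform distance.

\begin{lem}\label{lem:Type}
The map $\tp$ is Lipschitz on bounded subsets of $X$. If $(u_n)$ is a normalized block sequence in $\ell_p$, then $x$ and $\sum_n x(n) \otimes u_n$ have the same type.
\end{lem}

\begin{proof}
Let $\Gamma_x \colon [0,\infty] \to V$ be affine on each $[n,n+1]$, with $\Gamma_x(n)=\sum_{i<n}\widehat{x(i)}$ and $\Gamma_x(\infty)=P(x)$. Then $\tp(x) \circ \tau \circ \Gamma_x=\Gamma_x$. Suppose that $\|y\| \leq \|x\|$. Both types are constant after time $\|x\|^p$, and any $t \leq \|x\|^p$ can be written as $\tau(\Gamma_x(s))$. For such a $t$,
$$\|\tp(x)(t)-\tp(y)(t)\| \leq \|\Gamma_x(s)-\Gamma_y(s)\| + |\tau(\Gamma_y(s))-t| \leq 2\sum_n \|\widehat{x(n)}-\widehat{y(n)}\|.$$
We have $\|\widehat a-\widehat b\| \leq C(|a|+|b|)^{p-1}|a-b|$ for a constant $C=C(p,d)$, so H\"older's inequality gives the first assertion. For the second, replacing the entry $x(n)$ with the entries $u_n(i)x(n)$ only subdivides one segment of the polygonal line.
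\end{proof}

The core of this section is the following proposition.

\begin{prop}\label{prop:Main}
Let $f \colon X \to \R$ be of class $C^{p,+}$, and let $R>0$. There is a continuous real function $\varphi$ on the closure of $\{\tp(x) \mid \|x\|^p \leq R\}$ with the following property. For every $\eps>0$, there is a block subspace $Y \subseteq \ell_p$ such that $|f(x)-\varphi(\tp(x))| \leq \eps$ for all $x \in Y^d$ with $\|x\|^p \leq R$.
\end{prop}

We draw its consequences before proving it. Let $E=(\R^d,\|\cdot\|_E)$ be a normed space that embeds linearly isometrically into $\ell_p$. Put $P_E := \|\cdot\|_E^p \in V$ and $R_E := \tau(P_E)$. The linear isometric embeddings of $E$ into a subspace $Y \subseteq \ell_p$ are identified with the elements of
$$\Emb(E,Y) := \{x \in Y^d \mid P(x)=P_E\},$$
all of which satisfy $\|x\|^p=R_E$. Let $\cK_E$ be the set of paths $\gamma \colon [0,\infty) \to V$ such that $\gamma(0)=0$, $\gamma=P_E$ on $[R_E,\infty)$, and $\gamma(t)-\gamma(s) \in (t-s)\Delta$ whenever $0 \leq s<t \leq R_E$. This set is compact by the Arzel\`a--Ascoli theorem, and it contains the types of all elements of $\Emb(E,\ell_p)$.

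\begin{thm}\label{thm:DegreesP}
With this notation, the following hold.
\begin{enumerate}[(1)]
\item For every $f \colon \Emb(E,\ell_p) \to \R$ of class $C^{p,+}$, there is a continuous $\varphi \colon \cK_E \to \R$ such that, for every $\eps>0$, we have $|f-\varphi \circ \tp| \leq \eps$ on $\Emb(E,Y)$ for some block subspace $Y$.
\item For every subspace $Y$ linearly isometric to $\ell_p$, the set $\tp(\Emb(E,Y))$ is dense in $\cK_E$.
\item For every continuous $\varphi \colon \cK_E \to \R$, the function $\varphi \circ \tp$ is a uniform limit on $\Emb(E,\ell_p)$ of continuous polynomials on $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $R=R_E$. We begin with (2). Let $\gamma \in \cK_E$ and $J \geq 1$. Each increment $\gamma((j+1)R/J)-\gamma(jR/J)$, $j<J$, is a finite sum of vectors $\widehat a$. Listing the corresponding vectors $a$ in order, we get $x \in \Emb(E,\ell_p)$, supported in some $\{0,\ldots,r-1\}$, whose type agrees with $\gamma$ at all times $jR/J$. Hence $\tp(x)$ is within $2R/J$ of $\gamma$. Let $(y_n)$ be the image of $(e_n)$ under a linear isometry of $\ell_p$ onto $Y$. It is weakly null, so there are $n_0<\cdots<n_{r-1}$ and unit vectors $u_0<\cdots<u_{r-1}$ with all $\|y_{n_i}-u_i\|_p$ as small as we wish. The tuple $\sum_{i<r}x(i) \otimes y_{n_i}$ belongs to $\Emb(E,Y)$, and by Lemma \ref{lem:Type} its type is as close as we wish to $\tp(x)$.

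\smallskip

By (2), the function $\varphi$ of Proposition \ref{prop:Main} is defined on all of $\cK_E$. This gives (1).

\smallskip

For (3), given $L \in V^*$ and $j \in \N$, let $\varphi_{L,j}(\gamma) := \int_0^R t^j L(\gamma'(t))\,dt$. An integration by parts shows that $\varphi_{L,j}$ is continuous on $\cK_E$. These functions separate points, since a bounded measurable function on $[0,R]$ is determined almost everywhere by its moments. For $x \in \Emb(E,\ell_p)$,
$$\varphi_{L,j}(\tp(x)) = \sum_n L\big(\widehat{x(n)}\big)\int_0^1\Big(\sum_{i<n}|x(i)|^p+t|x(n)|^p\Big)^j dt.$$
This series converges on all of $X$, and its partial sums are homogeneous polynomials of degree $p(j+1)$, bounded by $\|L\|\,\|x\|^{p(j+1)}$. Its sum is therefore a continuous polynomial. We conclude by the Stone--Weierstrass theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Stab} and \ref{thm:Degrees}]
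For $E=\R$, we have $\Emb(E,Y)=S_Y$ and $\cK_E$ is a single point, so Theorem \ref{thm:DegreesP}(1) gives Theorem \ref{thm:Stab}. For $p=2$, the space $V$ is that of symmetric matrices, $\tau$ is the trace, and $\Delta$ consists of the positive semidefinite matrices of trace $1$. Taking $E=\ell_2^d$ gives Theorem \ref{thm:Degrees}.
\end{proof}

We turn to Proposition \ref{prop:Main}. As $p$ is even, $\|x\|^p$ is a polynomial on $X$. After multiplying $f$ by a smooth compactly supported function of $\|x\|^p$ that is equal to $1$ on $[0,R]$, we may assume that $f$ belongs to $\cF := \cF(X,p,M,\omega)$ for some $M$ and $\omega$. Fix a nonprincipal ultrafilter $\cU$ on $\N$. For $a \in \R^d$ and a bounded function $g \colon X \to \R$, define
$$T_ag(z) := \lim_{n \to \cU} g(z+a \otimes e_n).$$
The operator $T_a$ is linear and does not increase the supremum norm. By Lemma \ref{lem:Closed}, it maps $\cF$ into $\cF$. Let $\cB$ be the set of finitely supported $x \in X$ with $\|x\|^p \leq R$. For $x \in \cB$ supported in $\{0,\ldots,r-1\}$, put $T_x := T_{x(0)} \cdots T_{x(r-1)}$, so that
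$$T_xg(z)=\lim_{n_0 \to \cU} \cdots \lim_{n_{r-1} \to \cU} g\Big(z+\sum_{i<r}x(i) \otimes e_{n_i}\Big).$$
Finally, for $g \in \cF$ and $z \in X$, let $L_{g,z} \in V^*$ be defined by
$$L_{g,z}(\widehat a)=\frac{1}{p!}\lim_{n \to \cU}D^pg(z)(a \otimes e_n)^p.$$
This makes sense because the right-hand side is a homogeneous polynomial of degree $p$ in $a$. Note that $\|L_{g,z}\| \leq M$.

\begin{lem}\label{lem:Taylor}
For all $g \in \cF$, $x \in \cB$ and $z \in X$,
$$|T_xg(z)-g(z)-L_{g,z}(P(x))| \leq \|x\|^p\,\omega(\|x\|).$$
\end{lem}

\begin{proof}
Given $n_0<\cdots<n_{r-1}$, put $h_i := x(i) \otimes e_{n_i}$ and $z_i := z+\sum_{s<i}h_s$. Every point of the segment $[z_i,z_{i+1}]$ is within $\|x\|$ of $z$. By Taylor's formula,
$$\Big|g(z_{i+1})-g(z_i)-\sum_{j=1}^{p-1}\frac{1}{j!}D^jg(z_i)h_i^j-\frac{1}{p!}D^pg(z)h_i^p\Big| \leq |x(i)|^p\,\omega(\|x\|).$$
Sum over $i<r$ and take the iterated limit. The point $z_i$ depends only on $n_0,\ldots,n_{i-1}$, so by Lemma \ref{lem:LowOrder} the terms $D^jg(z_i)h_i^j$ with $1 \leq j<p$ tend to $0$ as $n_i \to \cU$. The terms of order $p$ add up in the limit to $L_{g,z}(P(x))$.
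\end{proof}

The next lemma is the replacement step of Lindeberg's method. Our operators need not commute, which is why the whole path $\tp(x)$ matters, and not only its endpoint $P(x)$.

\begin{lem}\label{lem:Lindeberg}
There is a function $\Omega$, with $\Omega(\eta) \to 0$ as $\eta \to 0^+$, such that the following holds. If $x,y \in \cB$ satisfy $\|\tp(x)-\tp(y)\|_\infty \leq \eta$, and $|x(n)|^p, |y(n)|^p \leq \eta$ for all $n$, then $\|T_xg-T_yg\|_\infty \leq \Omega(\eta)$ for all $g \in \cF$.
\end{lem}

\begin{proof}
Let $J := \lceil \eta^{-1/2} \rceil$. Split $x$ into consecutive, possibly zero, pieces $x^1,\ldots,x^J$, the first $j$ of which contain exactly the entries $x(n)$ such that $\sum_{i \leq n}|x(i)|^p \leq jR/J$. Then $\|x^1+\cdots+x^j\|^p$ falls short of $\min(jR/J,\|x\|^p)$ by at most $\eta$. Hence $\|x^j\|^p \leq R/J+\eta$, and $P(x^1)+\cdots+P(x^j)$ is within $\eta$ of $\tp(x)(jR/J)$. Split $y$ in the same way. We get $\|P(x^j)-P(y^j)\| \leq 6\eta$, so Lemma \ref{lem:Taylor} yields, for all $g \in \cF$,
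$$\|T_{x^j}g-T_{y^j}g\|_\infty \leq 6M\eta+(\|x^j\|^p+\|y^j\|^p)\,\omega\big((R/J+\eta)^{1/p}\big).$$
Now use the identity
$$T_x-T_y=\sum_{j=1}^J T_{x^1} \cdots T_{x^{j-1}}(T_{x^j}-T_{y^j})T_{y^{j+1}} \cdots T_{y^J}.$$
The factors on the right preserve $\cF$ and those on the left are contractions. We can therefore take $\Omega(\eta) := 6MJ\eta+2R\,\omega((R/J+\eta)^{1/p})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Main}]
For $x \in \cB$ and $N \geq 1$, let $x^{(N)} \in \cB$ be obtained by replacing each entry $a$ of $x$ with $N$ consecutive entries equal to $N^{-1/p}a$. It has the same type as $x$. Let $A := \{a \in \R^d \mid |a|^p \leq R\}$. By Lemma \ref{lem:Lindeberg}, the limit
$$H_ag := \lim_{N \to \infty}(T_{N^{-1/p}a})^Ng$$
exists in the supremum norm, uniformly in $a \in A$ and $g \in \cF$. By Lemma \ref{lem:Closed}, $H_ag \in \cF$. For $x \in \cB$, put $H_x := H_{x(0)}H_{x(1)}\cdots$, where all but finitely many factors are the identity. Replacing one factor at a time, we see that $T_{x^{(N)}}f \to H_xf$ uniformly. Applying Lemma \ref{lem:Lindeberg} to $x^{(N)}$ and $y^{(N)}$ gives, for all $x,y \in \cB$ and $\eta>0$,
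\begin{equation}\label{eq:Modulus}
\|\tp(x)-\tp(y)\|_\infty \leq \eta \quad \Longrightarrow \quad \|H_xf-H_yf\|_\infty \leq \Omega(\eta).
\end{equation}

This has two consequences. First, the formula $\varphi(\tp(x)) := H_xf(0)$ defines a uniformly continuous function on $\tp(\cB)$. We extend it to the closure of $\tp(\cB)$, which by Lemma \ref{lem:Type} contains $\tp(x)$ whenever $\|x\|^p \leq R$. Second, $\tp(\cB)$ is totally bounded by the Arzel\`a--Ascoli theorem, so $\cG := \{H_xf \mid x \in \cB\}$ is totally bounded in the supremum norm.

\smallskip

We now build a normalized block sequence $(u_n)$ such that, writing $Z_n$ for the compact set $\{\sum_{i<n}a_i \otimes u_i \mid a_i \in A\}$, we have
\begin{equation}\label{eq:Choice}
|g(z+a \otimes u_n)-H_ag(z)| \leq 2^{-n-1}\eps \qquad \text{for all } (g,z,a) \in \cG \times Z_n \times A.
\end{equation}
Suppose that the $u_i$, $i<n$, have been chosen. For each finitely supported unit vector $u$ lying after them, consider the function $(g,z,a) \mapsto g(z+a \otimes u)$ on $\cG \times Z_n \times A$. These functions have a common Lipschitz constant and their domain is totally bounded, so their pointwise closure is their uniform closure. Taking $u=N^{-1/p}(e_{k_1}+\cdots+e_{k_N})$ and using the definition of $H_a$, we see that $(g,z,a) \mapsto H_ag(z)$ lies in the pointwise closure. Hence $u_n$ can be chosen.

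\smallskip

Let $x \in \cB$, and put
$$c_n := \big(H_{x(n)}H_{x(n+1)}\cdots f\big)\Big(\sum_{i<n}x(i) \otimes u_i\Big).$$
Then $c_0=\varphi(\tp(x))$, and $c_n=f(\sum_i x(i) \otimes u_i)$ for large $n$. By \eqref{eq:Choice} applied to the function $g=H_{x(n+1)}H_{x(n+2)}\cdots f \in \cG$, we have $|c_{n+1}-c_n| \leq 2^{-n-1}\eps$. Therefore
$$\Big|f\Big(\sum_i x(i) \otimes u_i\Big)-\varphi(\tp(x))\Big| \leq \eps.$$
By continuity this holds whenever $\|x\|^p \leq R$. Let $Y$ be the closed span of $(u_n)$. The map $x \mapsto \sum_i x(i) \otimes u_i$ is an isometry of $X$ onto $Y^d$ that preserves types, so $Y$ is as required.
\end{proof}

\bigskip

\section{Arbitrary Banach spaces}\label{sec:General}

A \textit{bump} on a Banach space is a nonzero real function with bounded support. We use two known results; see also \cite[Chapter V]{DGZ}. By Deville \cite{Deville}, an infinite-dimensional Banach space with an infinitely differentiable bump contains an isomorphic copy of $c_0$ or of $\ell_p$ for some even $p$. By Wells \cite{Wells}, there is no bump on $c_0$ with a uniformly continuous derivative.

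\begin{proof}[Proof of Theorem \ref{thm:General}]
If $X$ contains a copy of $\ell_p$ with $p$ even, extend the $\ell_p$-norm of this copy to an equivalent norm on $X$, and apply Theorem \ref{thm:Stab}. Assume now that there is no such copy, and fix $f$ and $\eps$.

\smallskip

We claim that, given $\eta>0$, a compact set $K \subseteq X$ and a subspace $Z$, there is $u \in S_Z$ such that $|f(x+tu)-f(x)| \leq \eta$ for all $x \in K$ and $|t| \leq 4$. Suppose not. As $f$ is Lipschitz on bounded sets, there are finitely many pairs $(x_j,t_j) \in K \times [-4,4]$ such that
$$g(z) := \sum_j \big(f(x_j+t_jz)-f(x_j)\big)^2$$
is at least $\eta^2/4$ on $S_Z$. Also $g(0)=0$. Take a smooth $\chi \colon \R \to \R$ with $\chi(0)=1$ that vanishes on $[\eta^2/8,\infty)$. Then $\chi \circ g$ vanishes near $S_Z$. The function equal to $\chi \circ g$ on the unit ball of $Z$, and to $0$ elsewhere, is thus a bump on $Z$ with bounded derivatives of all orders. By Deville's theorem, $Z$ contains a copy of $c_0$, and restricting the bump to this copy contradicts Wells' theorem.

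\smallskip

Now follow Mazur's construction of a normalized basic sequence $(u_n)$ with basis constant at most $2$. At step $n$, it allows $u_n$ to be any unit vector in a certain subspace $Z$ of finite codimension. Choose $u_n$ by the claim, with $\eta=2^{-n-2}\eps$ and with $K$ the ball of radius $2$ in the span of the previous vectors. If $y=\sum_n t_nu_n$ has norm at most $1$, then its partial sums have norm at most $2$ and $|t_n| \leq 4$. Summing the increments gives $|f(y)-f(0)| \leq \eps/2$.
\end{proof}

\bigskip

\section{The relabelling process}\label{sec:Process}

Let $\ell_1^+$ be the positive cone of $\ell_1$. We identify $\R^n$ with the span of $e_0,\ldots,e_{n-1}$, and for $\theta>0$ we put $\Sigma_\theta := \{\zeta \in \mathbb{C} \setminus \{0\} \mid |\arg \zeta|<\theta\}$. This section is devoted to the following proposition.

\begin{prop}\label{prop:Lambda}
For every $\eps>0$, there are $l \in \N$, $\theta>0$ and a $(1+\eps)$-Lipschitz map $\Lambda \colon \ell_1^+ \to \ell_1^+$, with $\|\Lambda(y)\|_1=\|y\|_1$ for all $y$, that has the following properties.
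\begin{enumerate}[(1)]
\item For every $k \geq l$, every normalized block sequence in $\ell_1^+$ has a convex combination $y$ such that $\|\Lambda(y)-e_k\|_1 \leq \eps$.
\item For all $n$ and $k$, the function $y \mapsto \Lambda(y)(k)$ on $(0,\infty)^n$ extends to a holomorphic function on $(\Sigma_\theta)^n$ whose first partial derivatives are bounded by $1+\eps$.
\end{enumerate}
\end{prop}

Property (2) is needed only for smoothness, and property (1) already solves the distortion problem. Indeed, for $1 \leq p<\infty$ and $k \geq l$, put
\begin{equation}\label{eq:Ak}
A_k := \{x \in S_{\ell_p} \mid \|\Lambda(|x|^p)-e_k\|_1 \leq 2\eps\}.
\end{equation}
If $(u_n)$ is a normalized block sequence in $\ell_p$, then each convex combination $\sum t_n|u_n|^p$ equals $|x|^p$ for the unit vector $x=\sum t_n^{1/p}u_n$. The map $x \mapsto |x|^p$ is uniformly continuous from $S_{\ell_p}$ to $\ell_1$, so the gliding hump argument shows that \textit{$A_k$ meets every subspace of $\ell_p$}.

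\smallskip

Now let $p=2$, $x \in A_l$ and $x' \in A_{l+1}$. Then $\|x^2-x'^2\|_1 \geq (2-4\eps)/(1+\eps) \geq 2-6\eps$, that is, $\|\min(x^2,x'^2)\|_1 \leq 3\eps$. Writing $|xx'|=\min(|x|,|x'|)\max(|x|,|x'|)$, we get $|\langle x,x'\rangle| \leq \sqrt{6\eps}$. The equivalent norm $\sqrt{\eps}\,\|\cdot\|_2+\sup_{x \in A_l}|\langle x,\cdot\rangle|$ is thus at least $1$ on $A_l$ and at most $4\sqrt\eps$ on $A_{l+1}$. This recovers the theorem of \cite{OS} that $\ell_2$ is arbitrarily distortable.

\smallskip

We now construct $\Lambda$. In the rest of this section, $C$ denotes an absolute constant that may change from line to line. A \textit{configuration} is a finitely supported map $\mu \colon \N \times \N \to [0,\infty)$. We think of $\mu(i,\lambda)$ as the mass that lies on the \textit{site} $i$ and carries the \textit{label} $\lambda$, and we measure configurations in the $\ell_1$-norm $\|\cdot\|$. Let $y_\mu(i) := \sum_\lambda \mu(i,\lambda)$ be the mass of the site $i$. If intervals of lengths $y_\mu(0), y_\mu(1), \ldots$ are laid end to end on a line, then the distances between their midpoints are given by $\rho(i,i) := 0$ and
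$$\rho(i,j)=\rho(j,i) := \tfrac12 y_\mu(i)+\sum_{i<s<j}y_\mu(s)+\tfrac12 y_\mu(j) \qquad (i<j).$$
For $\delta>0$, put
$$\kappa_\delta(i,j) := \Big(1+\frac{\rho(i,j)}{\delta}\Big)^{-3}, \qquad S_\delta\mu(i,\lambda) := \sum_j \kappa_\delta(i,j)\,\mu(j,\lambda).$$
Thus $S_\delta\mu(i,\lambda)$ is a smoothed count of the mass with label $\lambda$ within distance $\delta$ of $i$. Note that $\rho$ and $\kappa_\delta$ depend on $\mu$. Finally, let $\delta_k := 2^{-4^k}$, so that $\delta_{k+1}=\delta_k^4$.

\begin{defin}
Let $k \in \N$ and let $\mu$ be a configuration. For $(i,\lambda) \in \supp\mu$ with $\lambda>k$, put
\begin{equation}\label{eq:Odds}
o(i,\lambda) := \left(\frac{S_{\delta_k^3}\mu(i,\lambda)}{\delta_k\,S_{\delta_k}\mu(i,\lambda)}\right)^{2^{-k}}, \qquad q(i,\lambda) := \frac{o(i,\lambda)}{1+o(i,\lambda)}.
\end{equation}
The configuration $\Phi_k\mu$ is obtained from $\mu$ by giving the label $k$ to the proportion $q(i,\lambda)$ of the mass $\mu(i,\lambda)$, simultaneously for all these pairs. No mass changes site.

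For a finitely supported $y \in \ell_1^+$, let $\widetilde y$ be the configuration that has the mass $y(i)$ on the site $i$, with label $i$. Put $\Psi_ky := \Phi_k\Phi_{k+1}\cdots\Phi_n\widetilde y$, where $n \geq \max(k,\max\supp y)$. This does not depend on $n$.
\end{defin}

\noindent The vector $\Lambda(y)$ will be the distribution of the labels in $\Psi_ly$, for a large $l$. Roughly speaking, step $k$ keeps the labels that are evenly spread at scale $\delta_k$, and overwrites those that are concentrated at scale $\delta_k^3$. The exponents $2^{-k}$ are summable, which will make the whole process Lipschitz. The scales decrease fast enough for each step to be decisive in spite of these exponents.

\smallskip

Say that a pair of sites $(i,j)$ \textit{covers} the site $s$ if $i \neq j$ and $\min(i,j) \leq s \leq \max(i,j)$.

\begin{lem}\label{lem:Sums}
Let $\mu$ be a configuration and $\delta>0$. Put $w := \mu/S_\delta\mu$ on $\supp\mu$, and $w := 0$ elsewhere.
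\begin{enumerate}[(a)]
\item For all $j$ and $\lambda$, we have $\sum_i w(i,\lambda)\kappa_\delta(i,j) \leq C$.
\item For all $s$, we have $\sum_\lambda \sum_{(i,j) \text{ covers } s} w(i,\lambda)\kappa_\delta(i,j)\mu(j,\lambda) \leq C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
If a set $I$ of sites has $\rho$-diameter at most $\delta$, then $S_\delta\mu(i,\lambda) \geq \frac18\sum_{j \in I}\mu(j,\lambda)$ for $i \in I$, so $\sum_{i \in I}w(i,\lambda) \leq 8$. Fix $j$ and $r \geq 0$. For each $n \in \N$, the sites $i$ with $r+n\delta \leq \rho(i,j)<r+(n+1)\delta$ form at most two such sets. Hence
\begin{equation}\label{eq:Tail}
\sum_{i \,:\, \rho(i,j) \geq r} w(i,\lambda)\kappa_\delta(i,j) \leq 16\sum_{n \in \N}\Big(1+\frac r\delta+n\Big)^{-3} \leq 24\Big(1+\frac r\delta\Big)^{-2}.
\end{equation}
Taking $r=0$ gives (a). For (b), let $Y_j$ be the total mass of the sites between $s$ and $j$, both included. If $(i,j)$ covers $s$, then $\rho(i,j) \geq Y_j/2$. By \eqref{eq:Tail}, the sum in (b) is at most
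$$24\sum_j y_\mu(j)\Big(1+\frac{Y_j}{2\delta}\Big)^{-2} \leq 48\int_0^\infty\Big(1+\frac{t}{2\delta}\Big)^{-2}dt=96\delta,$$
where the sums over $j \geq s$ and over $j \leq s$ are each compared with the integral.
\end{proof}

The formulas defining $\Phi_k$ will also be used for complex $\mu$, with the principal branch of the power in \eqref{eq:Odds}.

\begin{lem}\label{lem:Lipschitz}
Let $A \subseteq \N \times \N$ be finite, and let $A'$ be the union of $A$ and of the pairs $(i,k)$ such that $(i,\lambda) \in A$ for some $\lambda>k$. Let $0<\theta \leq 1/10$ and $\theta' := (1+2^{3-k})\theta$. Then $\Phi_k$ is a holomorphic map from $(\Sigma_\theta)^A$ to $(\Sigma_{\theta'})^{A'}$, and its derivative has norm at most $1+C2^{-k}$ for the $\ell_1$-norms. Moreover, $\Phi_k$ is $(1+C2^{-k})$-Lipschitz on the set of all configurations.
\end{lem}

\begin{proof}
If $\beta<\pi/2$, a nonempty sum of elements of $\Sigma_\beta$ lies in $\Sigma_\beta$, and its modulus is at least $\cos\beta$ times the sum of their moduli. Let $\mu \in (\Sigma_\theta)^A$. Then $1+\rho/\delta \in \Sigma_\theta$, $\kappa_\delta \in \Sigma_{3\theta}$, and $S_\delta\mu \in \Sigma_{4\theta}$ on $A$. The moduli of these three quantities are within absolute constant factors of the same quantities computed for the configuration $|\mu|$. It follows that $o$, $1-q=(1+o)^{-1}$ and $q=(1+o^{-1})^{-1}$ are holomorphic in $\mu$, with values in $\Sigma_{2^{3-k}\theta}$. This proves the first assertion. It also gives $|q| \leq 1$, $|1-q| \leq 1$ and
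$$|q|+|1-q| \leq 1/\cos(2^{3-k}\theta) \leq 1+2^{-k}.$$

Denote by a dot the derivative in a direction $\dot\mu \in \mathbb{C}^A$. We have
\begin{equation}\label{eq:Derivative}
\|D\Phi_k(\mu)\dot\mu\| \leq (1+2^{-k})\|\dot\mu\|+2\sum |\mu|\,|\dot q|, \qquad |\dot q| \leq 2^{-k}\sum_{\delta \in \{\delta_k,\delta_k^3\}}\frac{|\dot S_\delta|}{|S_\delta|},
\end{equation}
where $S_\delta$ stands for $S_\delta\mu$ and the first sum is over the pairs $(i,\lambda) \in A$ with $\lambda>k$. Let $\dot y(s) := \sum_\lambda\dot\mu(s,\lambda)$. Then $|\dot\rho(i,j)|$ is at most the sum of $|\dot y(s)|$ over the sites $s$ covered by $(i,j)$, and $|\dot\kappa_\delta| \leq 3|\kappa_\delta|\,|\dot\rho|/\delta$. Consequently, with $w$ and $\kappa_\delta$ now computed for $|\mu|$,
\begin{align*}
\sum_A|\mu|\frac{|\dot S_\delta|}{|S_\delta|} \leq{}& C\sum_{j,\lambda}|\dot\mu(j,\lambda)|\sum_i w(i,\lambda)\kappa_\delta(i,j)\\
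&+\frac C\delta\sum_s|\dot y(s)|\sum_\lambda\sum_{(i,j) \text{ covers } s}w(i,\lambda)\kappa_\delta(i,j)|\mu(j,\lambda)|.
\end{align*}
By Lemma \ref{lem:Sums}, this is at most $C\|\dot\mu\|$. Inserting it in \eqref{eq:Derivative} gives the bound on the derivative.

\smallskip

Finally, the support is constant along the open segment between two configurations, so the bound applies there. The map $\Phi_k$ is continuous on the closed segment, because $q(i,\lambda)$ is bounded, and is continuous wherever $\mu(i,\lambda)>0$. This gives the Lipschitz estimate.
\end{proof}

Multiplying these constants, we see that
\begin{equation}\label{eq:Composite}
\Phi_l\Phi_{l+1}\cdots\Phi_k \text{ is } (1+C2^{-l})\text{-Lipschitz for all } l \leq k.
\end{equation}
The next lemma says that the early steps of the process treat consecutive blocks almost independently. For configurations, $\mu<\mu'$ means that $y_\mu<y_{\mu'}$.

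\begin{lem}\label{lem:Additive}
If $v_1<\cdots<v_M$ belong to $\ell_1^+$, then $\|\Psi_k(\sum_r v_r)-\sum_r\Psi_kv_r\| \leq CM\delta_k$.
\end{lem}

\begin{proof}
We first show that, if $\mu=\mu_1+\mu_2$ with $\mu_1<\mu_2$, then
\begin{equation}\label{eq:OneCut}
\|\Phi_k\mu-\Phi_k\mu_1-\Phi_k\mu_2\| \leq C\delta_k.
\end{equation}
For $(i,\lambda) \in \supp\mu_r$, $r \in \{1,2\}$, let $t_\delta(i,\lambda) \in [0,1)$ be the proportion of the sum $S_\delta\mu(i,\lambda)$ that comes from the other piece. Distances between sites of $\mu_r$ are the same in $\mu_r$ and in $\mu$, so $S_\delta\mu_r=(1-t_\delta)S_\delta\mu$ at $(i,\lambda)$. The values of $q(i,\lambda)$ for $\mu$ and for $\mu_r$ therefore differ by at most $2(t_{\delta_k}+t_{\delta_k^3})$. Indeed, this is trivial if one of the two proportions exceeds $1/2$. Otherwise, we use that $q$ is a $1$-Lipschitz function of $\log o$, and that $|\log(1-t)| \leq 2t$ on $[0,1/2]$. By Lemma \ref{lem:Sums}(b), applied to the last site $s$ of $\mu_1$, we have $\sum \mu\, t_\delta \leq C\delta$. This proves \eqref{eq:OneCut}.

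\smallskip

Let $E_k$ be the norm in the statement. Using Lemma \ref{lem:Lipschitz} once and \eqref{eq:OneCut} $M-1$ times, we get $E_j \leq (1+C2^{-j})E_{j+1}+CM\delta_j$ for all $j$. Since $E_j=0$ for large $j$, it follows that $E_k \leq CM\sum_{j \geq k}\delta_j \leq CM\delta_k$.
\end{proof}

Suppose that $\mu=\mu_1+\cdots+\mu_M$ with $\mu_1<\cdots<\mu_M$ and $M \geq 2$. Call a label occurring in $\mu$ \textit{common} if it has the same total mass in each piece $\mu_r$, and \textit{private} if it occurs in only one piece.

\begin{lem}\label{lem:Sorting}
Let $l \leq k$. Suppose that all pieces have the same mass $b \leq \delta_k^3$, that $\|\mu\| \geq \delta_l$, and that each label occurring in $\mu$ is greater than $k$ and is either common or private. Let $\mu^\flat$ be obtained from $\mu$ by changing all private labels to $k$. Then
$$\|\Phi_l\Phi_{l+1}\cdots\Phi_k\mu-\mu^\flat\| \leq C2^{-l}\|\mu\|.$$
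\end{lem}

\begin{proof}
Let $l \leq j \leq k$ and $\delta := \delta_j$, so that $b \leq \delta^3$ and $M \geq \delta/b$. Note that $\delta^{2^{-j}}=2^{-2^j} \leq 2^{-j}$. We estimate the proportions $q$ used by $\Phi_j$ on either $\mu$ or $\mu^\flat$. In both cases, the distance between a site of the $r$-th piece and a site of the $r'$-th piece lies between $(|r-r'|-1)b$ and $(|r-r'|+1)b$.

\smallskip

Consider a private label of total mass $W$. On its sites, $S_{\delta^3} \geq W/8$ and $S_\delta \leq W$. Hence $1-q \leq 1/o \leq (8\delta)^{2^{-j}} \leq C2^{-j}$.

\smallskip

Consider now a common label, with mass $W$ in each piece. On its sites,
$$S_{\delta^3} \leq W\Big(3+2\sum_{n \geq 1}(1+nb/\delta^3)^{-3}\Big) \leq W\Big(3+\frac{\delta^3}{b}\Big) \leq \frac{4W\delta^3}{b}.$$
For each $r$, at least $\delta/b$ indices $r'$ satisfy $|r-r'| \leq \delta/b$, and the corresponding pieces lie within distance $2\delta$ of every site of the $r$-th piece. So $S_\delta \geq W\delta/(27b)$, and $q \leq o \leq (108\delta)^{2^{-j}} \leq C2^{-j}$.

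\smallskip

For $j=k$, these estimates give $\|\Phi_k\mu-\mu^\flat\| \leq C2^{-k}\|\mu\|$. Since the pieces have equal masses, all labels of $\mu^\flat$ are common, including $k$ if it occurs. Hence $\|\Phi_j\mu^\flat-\mu^\flat\| \leq C2^{-j}\|\mu\|$ for $l \leq j<k$. We conclude by adding these errors, using \eqref{eq:Composite}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Lambda}]
For a finitely supported $y \in \ell_1^+$, put $\Lambda(y)(\lambda) := \sum_i \Psi_ly(i,\lambda)$. This map preserves the norm, and it is $(1+C2^{-l})$-Lipschitz by \eqref{eq:Composite}. We extend it to $\ell_1^+$ by continuity. Let $\theta := \frac1{10}\prod_{k \in \N}(1+2^{3-k})^{-1}$. By Lemma \ref{lem:Lipschitz} and the chain rule, $\Lambda$ extends holomorphically to each $(\Sigma_\theta)^n$, with a derivative of norm at most $1+C2^{-l}$. It remains to prove (1) with $C2^{-l}$ in place of $\eps$, since we can then take $l$ large.

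\smallskip

Fix $k \geq l$ and a normalized block sequence $(z_n)$ in $\ell_1^+$. A first round of averaging pushes the labels as far out as we like.

\begin{claim}\label{claim:Far}
For every integer $L>k$, there are a finite nonnegative combination $v$ of the $z_n$, supported after $L$ and with $\|v\|_1=\delta_k^3$, and a configuration $\nu$ with $y_\nu=v$ whose labels are all at least $L$, such that $\|\Psi_{k+1}v-\nu\| \leq C2^{-k}\delta_k^3$.
\end{claim}

\begin{proof}
Put $b := \delta_L^3$, and let $M$ be the integer $\delta_k^3/b$. We may assume that all $z_n$ are supported after $L$. Let $\pi_n \in \ell_1^+$ be the distribution of the labels in $\Psi_{L+1}(bz_n)$. It has norm $b$ and is supported after $L$. Passing to a subsequence, assume that $(\pi_n)$ converges coordinatewise to some $\pi \in \ell_1^+$. Choose a finitely supported $\pi^* \in \ell_1^+$ such that $\|\pi-\pi^*\|_1<2^{-k}b$, and $\pi^*(\lambda)<\pi(\lambda)$ for all $\lambda \in \supp\pi^*$.

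\smallskip

We define $n_1<\cdots<n_M$ and configurations $\mu_1,\ldots,\mu_M$ inductively. At stage $r$, let $J \geq L$ bound $\supp\pi^*$ and all labels of $\mu_1,\ldots,\mu_{r-1}$. Choose $n_r$ so large that $\pi_{n_r} \geq \pi^*$ and $\sum_{\lambda \leq J}(\pi_{n_r}-\pi^*)(\lambda)<2^{-k}b$. In $\Psi_{L+1}(bz_{n_r})$, keep a mass $\pi^*(\lambda)$ of each label $\lambda \leq J$, and give the label $J+1$ to the excess. Call the result $\mu_r$. It is within $2^{1-k}b$ of $\Psi_{L+1}(bz_{n_r})$.

\smallskip

Let $\mu := \sum_r\mu_r$ and $v := \sum_r bz_{n_r}$. The labels of $\mu$ are greater than $L$. Those in $\supp\pi^*$ are common, and the others are private. By Lemma \ref{lem:Additive} and the equality $\delta_{L+1}=\delta_Lb$,
$$\|\Psi_{L+1}v-\mu\| \leq CM\delta_{L+1}+2^{1-k}Mb \leq C2^{-k}\delta_k^3.$$
Since $\|\mu\|=\delta_k^3 \geq \delta_{k+1}$, Lemma \ref{lem:Sorting} applies with $(k+1,L)$ in place of $(l,k)$. Together with \eqref{eq:Composite}, it shows that $\nu := \mu^\flat$ is as required.
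\end{proof}

In a second round of averaging, all labels will be private. Let $N := \delta_k^{-3}$. Apply Claim \ref{claim:Far} $N$ times, each time with $L$ greater than all sites and labels used so far. We obtain $v_1<\cdots<v_N$ and configurations $\nu_1<\cdots<\nu_N$ of mass $\delta_k^3$, whose sets of labels are pairwise disjoint and lie above $k$. Then $y := \sum_r v_r$ is a convex combination of the $z_n$. Put $\nu := \sum_r\nu_r$. By Lemma \ref{lem:Additive},
$$\|\Psi_{k+1}y-\nu\| \leq CN\delta_{k+1}+CN2^{-k}\delta_k^3 \leq C2^{-k}.$$
We have $\|\nu\|=1 \geq \delta_l$, so Lemma \ref{lem:Sorting} and \eqref{eq:Composite} give $\|\Psi_ly-\nu^\flat\| \leq C2^{-l}$. All the mass of $\nu^\flat$ has label $k$, hence $\|\Lambda(y)-e_k\|_1 \leq C2^{-l}$.
\end{proof}

\bigskip

\section{Smooth distorting norms}\label{sec:Norms}

Fix $p=m+\alpha$ as in Theorem \ref{thm:Sharp}. Let $l$, $\theta$ and $\Lambda$ be given by Proposition \ref{prop:Lambda} for $\eps=1/20$, and define $f \colon \ell_p \to \R$ by
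$$f(x) := \Lambda(|x|^p)(l).$$
This function is continuous, is even in each coordinate, and satisfies $0 \leq f(x) \leq \|x\|_p^p$.

\begin{prop}\label{prop:Smooth}
The function $f$ is of class $C^{m,\alpha}$, and $\|\cdot\|_p^p+cf$ is convex for all sufficiently small $c>0$.
\end{prop}

We first derive Theorem \ref{thm:Sharp} from this proposition.

\begin{proof}[Proof of Theorem \ref{thm:Sharp}]
Fix $0<c \leq 1/10$ such that $g := \|\cdot\|_p^p+cf$ is convex. The set $\{g \leq 1\}$ is the unit ball of an equivalent norm $N \geq \|\cdot\|_p$, and $g$ is of class $C^{m,\alpha}$ because $f$ and $\|\cdot\|_p^p$ are.

\smallskip

Let $x \neq 0$ and $z := x/N(x)$. By convexity, $Dg(z)z \geq g(z)-g(0)=1$. The implicit function theorem shows that $N$ is $m$ times continuously differentiable away from $0$, with
$$DN(x)=\frac{Dg(z)}{Dg(z)z}.$$
Differentiating further, we express $D^jN(x)$, for $j \leq m$, polynomially in terms of $z$, $1/N(x)$, $1/(Dg(z)z)$ and $Dg(z),\ldots,D^jg(z)$. All of these are bounded and $\alpha$-H\"older on each annulus $\{r \leq \|x\|_p \leq 1/r\}$. Multiplying $N$ by a smooth cutoff function of $\|x\|_p^p$ now shows that $N$ is a norm of class $C^{m,\alpha}$.

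\smallskip

Let $x \in S_{\ell_p}$ and $t := 1/N(x) \leq 1$. From $g(tx)=1$ we get $1-t^p=cf(tx) \leq c$. Since $\Lambda$ is $2$-Lipschitz, $|f(tx)-f(x)| \leq 2(1-t^p) \leq 2c$. Therefore
$$|1-N(x)^{-p}-cf(x)| \leq 2c^2 \leq c/5.$$
The sets $A_l$ and $A_{l+1}$ defined in \eqref{eq:Ak} meet every subspace, and we have $f \geq 9/10$ on $A_l$ and $f \leq 1/10$ on $A_{l+1}$. So $1-N^{-p}$ is at least $7c/10$ on $A_l$ and at most $3c/10$ on $A_{l+1}$. Hence $N$ is distorting.
\end{proof}

The proof of Proposition \ref{prop:Smooth} uses the multilinear Riesz--Thorin theorem (see \cite[Theorem 4.4.1]{BL}) in the following form. Given a $j$-linear form on the complex functions on a finite measure space with finitely many points, the set of $(1/r_1,\ldots,1/r_j) \in [0,1]^j$ for which it has norm at most a given constant on $L_{r_1} \times \cdots \times L_{r_j}$ is convex.

\begin{proof}[Proof of Proposition \ref{prop:Smooth}]
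We first study $f$ on $\R^n$. Here $C$ denotes constants that may depend on $p$, but not on $n$. By Proposition \ref{prop:Lambda}(2), the restriction of $f$ to $(0,\infty)^n$ extends holomorphically to $(\Sigma_{\theta/p})^n$, where it satisfies $|\partial_if(z)| \leq C|z(i)|^{p-1}$.

\smallskip

Let $x \in (0,\infty)^n$ and $1 \leq j \leq m+1$. The domain $(\Sigma_{\theta/p})^n$ contains all points $x+xh$ with $h \in \mathbb{C}^n$ and $\|h\|_\infty<\sin(\theta/p)$. Applying Cauchy's estimates to $\partial_if$ and summing over $i$, we get
$$|D^jf(x)(xh_1,\ldots,xh_j)| \leq C\Big(\sum_i x(i)^p|h_1(i)|\Big)\|h_2\|_\infty\cdots\|h_j\|_\infty.$$
Thus the form on the left is bounded on $L_1 \times L_\infty \times \cdots \times L_\infty$ for the measure with weights $x(i)^p$. By symmetry, the factor $L_1$ can be put in any position. Interpolating, we obtain
\begin{equation}\label{eq:Interpolated}
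|D^jf(x)(h_1,\ldots,h_j)| \leq C\prod_{s=1}^j\big\|x^{p/r_s-1}h_s\big\|_{r_s} \qquad \text{whenever } \sum_{s=1}^j\frac1{r_s}=1.
\end{equation}

For $j \leq m$, take all $r_s$ equal to $j$. H\"older's inequality then gives
\begin{equation}\label{eq:Bounds}
\|D^jf(x)\| \leq C\|x\|_p^{p-j}.
\end{equation}
For $j=m+1$, take $r_1=\cdots=r_m=p$ and $r_{m+1}=p/\alpha$. This bounds the derivative of $D^mf$ at $x$ in a direction $h$ by $C\|x^{\alpha-1}h\|_{p/\alpha}$. Join two points $x,x' \in (0,\infty)^n$ by the path $x_t := ((1-t)x^\alpha+tx'^\alpha)^{1/\alpha}$. It satisfies $\alpha x_t^{\alpha-1}\frac{d}{dt}x_t=x'^\alpha-x^\alpha$, so
\begin{equation}\label{eq:Holder}
\|D^mf(x)-D^mf(x')\| \leq C\|x^\alpha-x'^\alpha\|_{p/\alpha} \leq C\|x-x'\|_p^\alpha.
\end{equation}

It follows that the derivatives of $f$ of order at most $m$ extend continuously from $(0,\infty)^n$ to its closure. Let $\beta$ be a multi-index of order at most $m$ with $\beta_i \geq 1$. Using \eqref{eq:Interpolated} with $h_1=e_i$ and $r_1=1$, we get $|\partial^\beta f(x)| \leq Cx(i)^p\prod_s x(s)^{-\beta_s}$. As $\beta_i \leq m<p$, the extension of $\partial^\beta f$ vanishes on the face $x(i)=0$. Since $f$ is even in each coordinate, the extensions of its partial derivatives from the various orthants therefore agree on common faces. Hence $f$ is $m$ times continuously differentiable on $\R^n$, and \eqref{eq:Bounds} and \eqref{eq:Holder} hold on each closed orthant.

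\smallskip

For arbitrary $x,x' \in \R^n$, let $x''(i) := x(i)$ if $x(i)x'(i)>0$, and $x''(i) := 0$ otherwise. The point $x''$ shares a closed orthant with each of $x$ and $x'$, and is within $\|x-x'\|_p$ of both. So $D^mf$ is $\alpha$-H\"older on all of $\R^n$, with a constant independent of $n$. On $\ell_p$, the function $f$ is the pointwise limit of its compositions with the projections onto the spaces $\R^n$. Applying Lemma \ref{lem:Closed} on each ball, we conclude that $f$ is of class $C^{m,\alpha}$.

\smallskip

Finally, take $j=2$ and $r_1=r_2=2$ in \eqref{eq:Interpolated}. At every $x \in \R^n$ with no zero coordinate, we obtain
$$|D^2f(x)(h,h)| \leq C\sum_i|x(i)|^{p-2}h(i)^2.$$
The second derivative of $\|\cdot\|_p^p$ at such a point is $p(p-1)$ times the sum on the right. If $c \leq p(p-1)/C$, the continuously differentiable function $\|\cdot\|_p^p+cf$ thus has a nonnegative second derivative off the coordinate hyperplanes. It is therefore convex on every line of $\R^n$ that is not contained in one of these hyperplanes. By continuity it is convex on each $\R^n$, and hence on $\ell_p$.
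\end{proof}

\bigskip\bigskip

\begin{thebibliography}{99}

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \textit{Interpolation spaces. An introduction}, Springer, 1976.

\bibitem{BRD} T. Bice, N. de Rancourt, J. Hubi\v{c}ka and M. Kone\v{c}n\'y, \textit{Big Ramsey degrees in the metric setting}, arXiv:2303.14577, 2023.

\bibitem{BRHK} T. Bice, N. de Rancourt, J. Hubi\v{c}ka and M. Kone\v{c}n\'y, \textit{Oscillation stability by the Carlson--Simpson theorem}, arXiv:2501.18552, 2025.

\bibitem{Deville} R. Deville, \textit{Geometrical implications of the existence of very smooth bump functions in Banach spaces}, Israel J. Math. 67 (1989), 1--22.

\bibitem{DGZ} R. Deville, G. Godefroy and V. Zizler, \textit{Smoothness and renormings in Banach spaces}, Longman, 1993.

\bibitem{Gowers} W. T. Gowers, \textit{Lipschitz functions on classical spaces}, European J. Combin. 13 (1992), 141--151.

\bibitem{GM} W. T. Gowers and B. Maurey, \textit{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

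\bibitem{HH} P. Habala and P. H\'ajek, \textit{Stabilization of polynomials}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995), 821--825.

\bibitem{HJ} P. H\'ajek and M. Johanis, \textit{Smooth analysis in Banach spaces}, De Gruyter, 2014.

\bibitem{KM} J.-L. Krivine and B. Maurey, \textit{Espaces de Banach stables}, Israel J. Math. 39 (1981), 273--295.

\bibitem{Kurzweil} J. Kurzweil, \textit{On approximation in real Banach spaces}, Studia Math. 14 (1954), 214--231.

\bibitem{LL} J.-M. Lasry and P.-L. Lions, \textit{A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.

\bibitem{NS} A. S. Nemirovskii and S. M. Semenov, \textit{On polynomial approximation of functions on Hilbert space}, Math. USSR-Sb. 21 (1973), 255--277.

\bibitem{NVTS} L. Nguyen Van Th\'e and N. W. Sauer, \textit{The Urysohn sphere is oscillation stable}, Geom. Funct. Anal. 19 (2009), 536--557.

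\bibitem{OS} E. Odell and Th. Schlumprecht, \textit{The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{Pelczynski} A. Pe{\l}czy\'nski, \textit{A property of multilinear operations}, Studia Math. 16 (1957), 173--182.

\bibitem{Pestov} V. Pestov, \textit{Forty-plus annotated questions about large topological groups}, arXiv:math/0512564, 2005.

\bibitem{Schlumprecht} Th. Schlumprecht, \textit{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991), 81--95.

\bibitem{Trotter} H. F. Trotter, \textit{An elementary proof of the central limit theorem}, Arch. Math. 10 (1959), 226--234.

\bibitem{Wells} J. Wells, \textit{Differentiable functions on $c_0$}, Bull. Amer. Math. Soc. 75 (1969), 117--118.

\end{thebibliography}

\end{document}
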